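\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L_\gamma}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Ideal MHD at a conducting wall]{Ideal MHD at a perfectly conducting wall:\\ the exact loss of regularity, and solutions from $H^3$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ideal compressible magnetohydrodynamics in a domain with a perfectly conducting boundary. For the linearized problem, a source in $H^s$ produces a solution in $H^{2s/3+1/2}$, and this exponent cannot be raised; the classical theory gives $H^{s/2}$. For the nonlinear problem we prove local existence and uniqueness for initial data in $H^3$, as for the Euler equations.
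\end{abstract}
\maketitle

\section{Introduction and main results}

A perfectly conducting wall is a characteristic boundary for the equations of ideal compressible magnetohydrodynamics (MHD). At such a boundary the solution of a hyperbolic system may have fewer normal derivatives than its data, see Majda and Osher \cite{MO} and Rauch \cite{R}. The usual remedy is the anisotropic space $H^m_*$ of Chen \cite{C}, where one normal derivative counts as two tangential ones. It lies between $H^m$ and $H^{[m/2]}$.

For MHD, Yanagisawa and Matsumura \cite{YM} constructed local solutions in $H^m_*$ with $m\ge8$. Secchi \cite{S1,S2} proved well-posedness in these spaces and reached $m\ge6$, which to our knowledge is the lowest regularity treated so far. Some loss is unavoidable: Ohno and Shirota \cite{OS} showed that the linearized problem is not well posed in $H^m$ for $m\ge2$. The two-for-one rule remains the basis of recent work, for instance on the incompressible limit \cite{WZ}; see also \cite{GW} for planar domains with corners. In contrast, $H^3$ data suffice for MHD without a boundary \cite{K}, and for the Euler equations with a rigid wall \cite{Sc}.

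These results leave two questions open. How much regularity is really lost at a conducting wall? Does the loss force one to assume more than $H^3$ on the data? We answer the first exactly for the linearized problem, and the second in the negative.

For the linearized problem we use an idea of Morando, Secchi and Trebeschi \cite{MST}. They move an a priori estimate from one conormal Sobolev level to another by a conormal operator whose commutator with the normal derivative is again a multiple of the normal derivative. The equation then turns this commutator into a lower order term. We apply this device to the successive normal derivatives of the solution, at fractional levels dictated by the structure of MHD. In the nonlinear problem a similar use of the equation is made for derivatives weighted by powers of the distance to the wall.

\medskip
Let $\Omega$ be a bounded domain of $\R^3$ with smooth boundary $\Gamma$, or the slab $(0,1)\times\mathbb T^2$. Let $n$ be the outer normal, extended to $\overline\Omega$ as a smooth gradient. The unknown is $U=(q,v,H,S)$: total pressure, velocity, magnetic field and entropy. The density $\rho$ is a smooth function of $p=q-|H|^2/2$ and $S$. We let $\mathcal U$ be the open set of states where $\rho>0$ and $\mu:=\rho_p/\rho>0$. For a state $\hat U$ and $u=(q,v,b,S)$, put $\hat D_t=\partial_t+\hat v\cdot\nabla$ and
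\begin{equation}\label{L}
L(\hat U)u:=\begin{pmatrix}
\hat\mu(\hat D_tq-\hat H\cdot\hat D_tb)+\dv v\\
\hat\rho\,\hat D_tv-\hat H\cdot\nabla b+\nabla q\\
\hat D_tb-\hat H\cdot\nabla v-\hat\mu\hat H(\hat D_tq-\hat H\cdot\hat D_tb)\\
\hat D_tS\end{pmatrix}.
\end{equation}
This operator is symmetric hyperbolic. The nonlinear problem reads
\begin{equation}\label{NL}
L(U)U=0,\quad\dv H=0\ \text{ in }\Omega,\qquad v\cdot n=H\cdot n=0\ \text{ on }\Gamma,\qquad U_{|t=0}=U_0 .
\end{equation}
The equations determine $U_j=\partial_t^jU(0)$ from $U_0$. We call $U_0$ \emph{admissible of order $m$} if it takes values in a compact subset of $\mathcal U$, $\dv H_0=0$, and on $\Gamma$ one has $H_0\cdot n=0$ and $v_j\cdot n=0$ for $0\le j<m$.

The linearized problem, with source $f=(f_1,f_2,f_3)$, is
\begin{equation}\label{LIN}
\begin{cases}
\hat\mu(\hat D_tq-\hat H\cdot\hat D_tb)+\dv v+B_1u=f_1,\\
\hat\rho\,\hat D_tv-\hat H\cdot\nabla b+\nabla q+B_2u=f_2,\\
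\partial_tb+\hat v\dv b-\nabla\times(\hat v\times b+v\times\hat H)=0,\\
\hat D_tS+B_3u=f_3,\\
v\cdot n=0\ \text{ on }\Gamma,\qquad u=0\ \text{ in the past.}
\end{cases}
\end{equation}
We make the following assumption.
\begin{itemize}
\item[$(H)$] The state $\hat U$ and the matrices $B_i$ are smooth on $\R\times\overline\Omega$ and bounded with all their derivatives. The values of $\hat U$ lie in a compact subset of $\mathcal U$, and $\hat v\cdot n=\hat H\cdot n=0$ on $\Gamma$.
\end{itemize}
After an extension in time, this covers the linearization about any smooth solution of \eqref{NL}. Write $Q_T=(-\infty,T)\times\Omega$, with $T>0$.

\begin{theorem}\label{T1}
Assume $(H)$.
\begin{itemize}
\item[1.] Let $s\ge9/4$ and $\sigma=\frac23s+\frac12$. If $f\in H^s(Q_T)$ vanishes for $t<0$, the solution of \eqref{LIN} belongs to $H^\sigma(Q_T)$ and
\begin{equation}\label{est}
\|u\|_{H^\sigma(Q_T)}\le C\|f\|_{H^s(Q_T)} .
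\end{equation}
\item[2.] Let $\Omega$ be the slab, $B_i=0$, and let $\hat U$ be constant with $\hat v=0$ and $\hat H=he_2\ne0$. If \eqref{est} holds for some $s,\sigma\ge0$ and all smooth $f$ vanishing for $t<0$, then $\sigma\le\frac23s+\frac12$.
\end{itemize}
\end{theorem}

The norm $\tn{\cdot}_m$ in the next statement is defined in \eqref{wn}, with $a=1/3$. It measures in $L^2$ all derivatives of order at most $m$. Those containing $k\ge2$ normal derivatives carry the weight $\operatorname{dist}(x,\Gamma)^{(k-1)/3}$.

\begin{theorem}\label{T2}
Let $m\ge3$ be an integer and let $U_0\in H^m(\Omega)$ be admissible of order $m$. There is $T>0$, depending only on $\Omega$, the equation of state, a bound for $\|U_0\|_{H^3}$ and a compact subset of $\mathcal U$ containing the values of $U_0$, such that \eqref{NL} has a unique solution $U\in C^1([0,T]\times\overline\Omega)$. It satisfies
\[
\tn{U(\cdot)}_m\in L^\infty(0,T),\qquad U\in L^\infty\big(0,T;H^{(2m+1)/3}(\Omega)\big).
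\]
For data obeying the same bounds, the map $U_0\mapsto U$ is Lipschitz from $L^2$ to $C([0,T];L^2)$ and continuous from $L^2$ to $C^1([0,T]\times\overline\Omega)$.
\end{theorem}

Thus one third of the derivatives is lost asymptotically, rather than one half. The exponent in Theorem \ref{T2} is $1/6$ below that of Theorem \ref{T1}, and we do not close this gap. We do not treat nonlinear data in $H^s$ with $5/2<s<3$, nor continuity in the top norm.

Section \ref{fs} introduces the function spaces and Section \ref{tt} the tools. The estimate \eqref{est} is proved in Section \ref{p1}, and Theorem \ref{T2} in Section \ref{p2}. Appendix \ref{A} contains the proofs of the technical lemmata. Appendix \ref{B} gives the example behind statement 2 of Theorem \ref{T1}.

\section{Function spaces}\label{fs}

Near $\Gamma$ we use coordinates in which $x_1$ is the distance to $\Gamma$ and $x_2,x_3$ are constant along the normals. Vectors are written in an orthonormal frame with $e_1=\nabla x_1$, and $v'=(v_2,v_3)$. We fix a partition of unity whose boundary patches lie in $\{x_1<1/2\}$. The norms below are stable under multiplication by smooth functions and under changes of patch. Away from $\Gamma$ they are ordinary Sobolev norms. Global norms are obtained by summing over the patches.

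\subsection{Conormal spaces}
Here $x'=(t,x_2,x_3)$ and $\gamma\ge1$. Following \cite{NT,MST}, put $w^\sharp(x_1,x')=e^{x_1/2}w(e^{x_1},x')$ and
\[
\|w\|_r=\|(\gamma^2+|D|^2)^{r/2}w^\sharp\|_{L^2(\R^4)},\qquad
|w|_r=\|\Lambda^rw_{|x_1=0}\|_{L^2(\R^3)},
\]
where $\Lambda=(\gamma^2+|D'|^2)^{1/2}$. For integer $r\ge0$, $\|w\|_r$ measures up to $r$ applications of $\gamma$, $x_1\partial_1$, $\partial_t$, $\partial_2$, $\partial_3$. The letter $\cO$ denotes any combination of these five operators and the identity with smooth matrix coefficients. The letter $\cB$ denotes any smooth matrix. Both may change from one occurrence to the next.

For $r,\theta\ge0$ and $w$ supported in a patch we have, uniformly in $\gamma$,
\begin{equation}\label{basic}
\begin{gathered}
\gamma^\theta\|w\|_r\le\|w\|_{r+\theta},\qquad\|\cO w\|_r\le C\|w\|_{r+1},\qquad\|w\|_r\le C\|w\|_{H^r_\gamma},\\
|w|_{r+1/2}\le C(\|w\|_{r+1}+\|\partial_1w\|_r).
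\end{gathered}
\end{equation}
Here $H^r_\gamma$ is the usual Sobolev space, with $\gamma$ counted as a derivative.

\subsection{Weighted spaces}
Let $a\in\{1/3,1/2\}$ and $\omega_k=a(k-1)_+$. Multi-indices $\beta=(\beta_0,\dots,\beta_3)$ include $\partial_0=\partial_t$. At a fixed time we set
\begin{equation}\label{wn}
\tn{u}_m=\sum_{|\beta|\le m}\|x_1^{\omega_{\beta_1}}\partial^\beta u\|,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\R^3_+)$. The value $a=1/2$ serves only to construct smooth solutions. We use Hardy's inequality
\begin{equation}\label{hardy}
\|x_1^\nu g\|\le C\|x_1^{\nu+1}\partial_1g\|\qquad(\nu>-1/2),
\end{equation}
and the classical embedding of weighted Sobolev spaces \cite{G},
\begin{equation}\label{emb}
\|u\|_{H^{m-\omega_m}}\le C\tn{u}_m .
\end{equation}

\begin{lemma}\label{Lemb}
Let $u$ be smooth and supported in a boundary patch. Let $j=|\beta|$ and $g=x_1^{\omega_{\beta_1}}\partial^\beta u$.

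(i) If $a=1/3$, then $\|g\|_{L^p}\le C\tn u_{j+1}$ for $2\le p\le9/2$, $\|g\|_{L^\infty}\le C\tn u_{j+2}$, and $\|u\|_{C^{1,1/12}}\le C\tn u_3$. If also $\beta_1=0$ and $u_{|x_1=0}=0$, then
\[
\|x_1^{-1/3}g\|_{L^{18/5}}\le C\tn u_{j+1},\qquad\|x_1^{-1/3}g\|_{L^\infty}\le C\tn u_{j+2}.
\]

(ii) If $a=1/2$, then $\|g\|_{L^\infty}\le C\tn u_{j+4}$. If also $\beta_1=0$ and $u_{|x_1=0}=0$, then $\|x_1^{-1/2}g\|\le C\tn u_{j+1}$ and $\|x_1^{-1/2}g\|_{L^\infty}\le C\tn u_{j+4}$.
\end{lemma}

\section{Preliminaries and technical tools}\label{tt}

\subsection{The operator near the wall}
Throughout, $\hat U$ is smooth and $\hat v\cdot n=\hat H\cdot n=0$ on $\Gamma$. In a boundary patch $L(\hat U)$ equals
\[
L=\sum_{j=0}^3A_j(x,\hat U)\partial_j
\]
plus a matrix depending smoothly on $(x,\hat U)$. The $A_j$ are symmetric and $A_0>0$. The rows of $L$ are those of \eqref{L}, with $\hat D_t$ and $\hat H\cdot\nabla$ acting on frame components, $\nabla q$ replaced by $(\partial_1q,\nabla'q)$, and $\dv v$ by $\partial_1v_1+\dv'v'$. Here $\nabla'=(e_2\cdot\nabla,e_3\cdot\nabla)$ and $\dv'v'=\nabla'\cdot v'$. Likewise
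\begin{equation}\label{divb}
\dv b=\partial_1b_1+\dv'b'+\cB b .
\end{equation}
Let $E$ be the constant symmetric matrix with $Eu\cdot u=2qv_1$. Then
\begin{equation}\label{A1}
A_1u\cdot u=Eu\cdot u+\hat v_1A_0u\cdot u-2\hat H_1\,v\cdot b ,
\end{equation}
so $A_1=E$ on the wall.

Hence the boundary matrix has constant rank, and the condition $v\cdot n=0$ is maximal nonnegative. We use the linear theory of \cite{R}: such a problem has a unique $L^2$ solution, which is $C^\infty$ when the coefficients and data are $C^\infty$ and compatible to all orders. If the coefficients are bounded with all their derivatives and the data are compactly supported, each Sobolev norm of the solution grows at most exponentially in time.

\subsection{Shifting the energy estimate}
We quote the following from \cite[Sections 3 and 4.2--4.4]{MST}.

\begin{proposition}\label{PJ}
For each real $r$ there is a scalar conormal operator $J=\lambda^{r,\gamma}_\chi(Z)$ with the following properties, uniformly in $\gamma$. It preserves smoothness up to the boundary and enlarges supports by as little as we wish. The trace of $Jw$ is a tangential operator applied to the trace of $w$. Moreover
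\[
\|Jw\|_0\le C\|w\|_r,\qquad\|w\|_r\le\|Jw\|_0+C\gamma^{-1}\|w\|_0,\qquad\|[J,\cO]w\|_0\le C\|w\|_r,
\]
and $[J,\partial_1]=J'\partial_1$ for a scalar operator $J'$ with $\|J'w\|_0\le C\|w\|_{r-1}$.
\end{proposition}

Let $\cL=\gamma A_0+L+B$, with $B$ a given smooth matrix. By \eqref{A1}, $\cL=E\partial_1+\cO$. Split the unknown as
\[
u=(q,y,z),\qquad y=(v_1,b_1),\qquad z=(v',b',S).
\]
Let $\cM$ be the $(z,z)$ block of $\gamma A_0+L$. It is symmetric hyperbolic and of type $\cO$. Its restriction $\cM_0$ to the wall is a tangential operator.

\begin{lemma}\label{Lshift}
Let $r\ge0$ and let $\gamma$ be large. Let $w,G,z,\kappa$ be smooth and supported in a patch. Assume that, on the wall, the $q$-component or the $v_1$-component of $w$ equals $G$. Then
\begin{gather}
\gamma\|w\|_r\le C\big(\|\cL w\|_r+\|G\|_{r+1}+\|\partial_1G\|_r\big),\label{sh1}\\
\gamma\|z\|_r\le C\|\cM z\|_r,\qquad\gamma|\kappa|_r\le C|\cM_0\kappa|_r.\label{sh2}
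\end{gather}
\end{lemma}

\begin{proof}
Subtracting $G$ from the relevant component, we may assume $G=0$. The same component of $Jw$ then vanishes on the wall. By \eqref{A1} the energy method gives $\gamma\|Jw\|_0\le C\|\cL Jw\|_0$. Now
\[
[J,\cL]w=[J,\cO]w+J'E\partial_1w=[J,\cO]w+J'(\cL w-\cO w).
\]
So $\gamma\|Jw\|_0\le C(\|\cL w\|_r+\|w\|_r)$, and \eqref{sh1} follows for large $\gamma$. For $\cM$ there is neither a boundary term nor the term $E\partial_1$, and the same proof applies. For $\cM_0$ use $\Lambda^r$ in place of $J$.
\end{proof}

\subsection{Boundary layers}
We say that a map $\mathcal S$ from functions on the wall to functions on the half-space \emph{has order $j$} if, uniformly in $\gamma$,
\begin{equation}\label{order}
\|\partial_1^l\mathcal Sh\|_r\le C|h|_{r+j+\frac32l-\frac34}\qquad(l\in\mathbb N,\ r\ge0).
\end{equation}
Applying $\cO$ raises the order by $1$, and applying $\partial_1$ raises it by $3/2$.

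\begin{lemma}\label{Llayer}
Let $\mathcal S=\chi(x')\,\phi(x_1\Lambda^{3/2})\Lambda^j$, with $\chi\in C_0^\infty(\R^3)$ and $\phi\in C_0^\infty([0,1/2))$. Then $\mathcal S$ and $\cM_0\mathcal S-\mathcal S\cM_0$ have order $j$, and $x_1\mathcal S$ has order $j-3/2$.
\end{lemma}

\subsection{Products in the weighted spaces}
Let $m_0=3$ if $a=1/3$, and $m_0=11$ if $a=1/2$. For $m\ge m_0$ put $m'=\max(m_0,m-1)$. Let $U,\hat U$ be smooth on $[0,T]\times\overline\Omega$, with $\hat U$ valued in a fixed compact subset of $\mathcal U$. Set
\begin{equation}\label{MN}
M=\sup_{[0,T]}\big(\tn U_{m'}+\tn{\hat U}_{m'}\big),\qquad N(t)=1+\tn{U(t)}_m+\tn{\hat U(t)}_m .
\end{equation}
We write $C(\cdot)$ for increasing functions.

\begin{lemma}\label{Lprod}
(i) If $G$ is smooth and supported in a patch with respect to $x$, then $\tn{G(x,\hat U,U)}_m\le C(M)N$.

(ii) Let $V=\chi U$, with $\chi$ a cutoff. If $\beta=\beta'+\beta''$, $|\beta|\le m$ and $\beta'\ne0$, then
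\[
\big\|x_1^{\omega_{\beta_1}}\,\partial^{\beta'}[A_j(x,\hat U)]\;\partial^{\beta''}\partial_jV\big\|\le C(M)N,\qquad j=0,\dots,3 .
\]
\end{lemma}

\section{Proof of Theorem \ref{T1}, statement 1}\label{p1}

\subsection{The strategy of the proof}
Let $u$ be smooth and supported in a space-time boundary patch, with $y=0$ on the wall. Put $F=\cL u$ and $d=\dv b$. From \eqref{L} and \eqref{divb} we read off
\begin{align}
\partial_1y&=\cO u+\cB F+\cB d,\label{ey}\\
\partial_1q&=\cO y+\cB u+F_{v_1},\label{eq}\\
\cM z&=\cO q+x_1\cO y+\cB u+F_z.\label{ez}
\end{align}
The essential feature is that no derivative of $z$ occurs in \eqref{eq}. Hence $\partial_1^2q$ costs two conormal derivatives of $u$, and $\partial_1^2z$ costs three. The first two normal derivatives are cheaper still. We estimate them by Lemma \ref{Lshift}, after removing a layer of width $\Lambda^{-3/2}$.

Fix an even integer $K\ge2$ and put
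\[
s=\tfrac32K-\tfrac34,\qquad r_0=s,\quad r_1=s-1,\quad r_2=s-\tfrac94,\quad r_k=r_{k-2}-3\quad(3\le k\le K).
\]
Then $r_K=0$, $r_0-r_1=1$, and $r_{k-1}-r_k\ge5/4$ for $k\ge2$. Define
\[
\|w\|_Y=\sum_{k=0}^K\|\partial_1^kw\|_{r_k}+|\partial_1w|_{s-3/2}.
\]
Since $K\le k+r_k\le s$, we have
\begin{equation}\label{HY}
C^{-1}\|w\|_{H^K}\le\|w\|_Y\le C\|w\|_{H^s_\gamma}.
\end{equation}

\begin{proposition}\label{Ploc}
Let $\cR=\|u\|_Y+\|F\|_Y+\|d\|_Y$. For large $\gamma$, $\|u\|_Y\le C\gamma^{-1/4}\cR$.
\end{proposition}

The proof occupies the next three subsections. We use repeatedly that commuting $\partial_1^k$ with an operator $\cO$ produces terms $\cB\partial_1^k$ and $\cO\partial_1^l$ with $l<k$.

\subsection{The first normal derivative and its trace}
As $v_1=0$ on the wall, \eqref{sh1} gives $\gamma\|u\|_s\le C\cR$. Next,
\[
\cL\partial_1u=\partial_1F+\cO u+\cB\partial_1u .
\]
On the wall $\cO y=0$, so \eqref{eq} gives $\partial_1q=G:=\cB u+F_{v_1}$ there. We apply \eqref{sh1} to $\partial_1u$ with $r=s-1$. Together with \eqref{basic} this yields
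\begin{equation}\label{first}
\gamma\big(\|u\|_s+\|\partial_1u\|_{s-1}+|u|_{s-1/2}\big)+|F|_{s-1/2}+|d|_{s-1/2}+|\partial_1q|_{s-1/2}\le C\cR .
\end{equation}
By \eqref{first} and \eqref{ey}, $\gamma|\partial_1(q,y)|_{s-3/2}\le C\cR$.

Let $\kappa=\partial_1z_{|x_1=0}$. Differentiating \eqref{ez} we find, on the wall,
\[
\cM_0\kappa=\cO\partial_1q+\cO u+\cB\partial_1u+\partial_1F_z .
\]
Therefore \eqref{first} and \eqref{sh2} give
\begin{equation}\label{kap}
\gamma|\kappa|_{s-3/2}+|\cM_0\kappa|_{s-3/2}\le C\cR .
\end{equation}

\subsection{The second normal derivative}
Freeze all coefficients at $x_1=0$, and let $D=\gamma+\hat D_t$ and $X=\hat H\cdot\nabla$. These operators are now tangential. Define
\begin{gather*}
Pz=\big(\dv'v'-\hat\mu\hat H'\cdot Db',\ \dv'b'\big),\\
Qy=\hat\rho Dv_1-Xb_1,\qquad Q'y=Db_1-Xv_1 .
\end{gather*}
Then $\cL=\mathcal L^0+\mathcal T$. The $q$-, $v_1$-, $b_1$- and $z$-rows of $\mathcal L^0u$ are
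\begin{equation}\label{rows}
\partial_1v_1+(Pz)_1+\hat\mu Dq,\qquad\partial_1q+Qy,\qquad Q'y,\qquad\cM_0z+\cO q .
\end{equation}
The remainder $\mathcal T$ is a matrix plus $x_1$ times a first order operator in $\gamma,\partial_1,\partial_{x'}$. Since $(\cM_0z)_{b'}=Db'-Xv'+\hat\mu\hat H'(\hat H'\cdot Db')$, comparing second order terms gives
\begin{equation}\label{id}
Q'Pz=\dv'(\cM_0z)_{b'}+\cO z .
\end{equation}

Choose $\phi$ with $\phi(\tau)=\tau^3/6$ near $0$, and $\chi=1$ on the support of $\kappa$. Define the layer $\ell=(\ell_q,\ell_y,\ell_z)$ by
\[
\Psi=\chi\,\phi(x_1\Lambda^{3/2})\Lambda^{-9/2}\kappa,\qquad
\ell_q=QP\Psi,\quad\ell_y=-P\partial_1\Psi,\quad\ell_z=\partial_1^2\Psi .
\]
On the wall, $\ell_y=0$ and $\partial_1\ell_z=\kappa$. As functions of $\kappa$, the components $\ell_q,\ell_y,\ell_z$ have orders $-5/2$, $-2$, $-3/2$.

We claim that $\cL\ell$ has order $-3/2$ as a function of $(\kappa,\cM_0\kappa)$. For $\mathcal T\ell$ this follows from Lemma \ref{Llayer}. The four rows \eqref{rows} are treated as follows.
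\begin{itemize}
\item The first equals $\hat\mu D\ell_q$, of order $-3/2$.
\item The second vanishes.
\item By \eqref{id}, the third is $-\dv'(\cM_0\partial_1\Psi)_{b'}+\cO\partial_1\Psi$. Commuting $\cM_0$ onto $\kappa$ by Lemma \ref{Llayer}, we see that it has order $-2$.
\item The fourth is $\cM_0\partial_1^2\Psi+\cO\ell_q$, which has order $-3/2$ in the same way.
\end{itemize}

Put $[w]=\sum_{l\le2}\|\partial_1^lw\|_{r_2+2-l}\le C\|w\|_Y$. Since $r_2+\frac34=s-\frac32$, \eqref{order} and \eqref{kap} give
\begin{equation}\label{lay}
\gamma[\ell]+[\cL\ell]\le C\cR .
\end{equation}

Let $u^0=u-\ell$ and $F^0=\cL u^0$, so that $[u^0]+[F^0]\le C\cR$. On the wall $y^0=0$ and $\partial_1z^0=0$. By \eqref{eq} we also have $\partial_1q^0=\cB u^0+F^0_{v_1}$ there. Now differentiate the $q$-row of $\cL u^0=F^0$. The term $P\partial_1z^0$ vanishes on the wall, so $\partial_1^2v_1^0$ agrees on the wall with
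\[
G=-\hat\mu D(\cB u^0+F^0_{v_1})+\partial_1F^0_q+\cO u^0+\cB\partial_1u^0 .
\]
This function satisfies $\|G\|_{r_2+1}+\|\partial_1G\|_{r_2}\le C([u^0]+[F^0])$. Moreover
\[
\cL\partial_1^2u^0=\partial_1^2F^0+\cO u^0+\cO\partial_1u^0+\cB\partial_1^2u^0 .
\]
Hence \eqref{sh1} gives $\gamma\|\partial_1^2u^0\|_{r_2}\le C\cR$. With \eqref{lay} we obtain $\gamma\|\partial_1^2u\|_{r_2}\le C\cR$.

\subsection{Higher normal derivatives}
Let $3\le k\le K$. Since $r_k+3=r_{k-2}$, \eqref{ey} gives
\begin{equation}\label{hy}
\|\partial_1^ly\|_{r_k+2}\le C\cR\qquad(l\le k-1).
\end{equation}
Since $r_k+5/4\le r_{k-1}$, \eqref{eq} with \eqref{hy}, and \eqref{ey}, give
\begin{equation}\label{hq}
\|\partial_1^kq\|_{r_k+1}+\|\partial_1^ky\|_{r_k+1/4}\le C\cR .
\end{equation}
Finally, \eqref{ez} gives
\[
\cM\partial_1^kz=\cO\partial_1^kq+x_1\cO\partial_1^ky+\cB\partial_1^ku+\sum_{l<k}\cO\partial_1^lu+\partial_1^kF_z .
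\]
The second term is a conormal operator of order two applied to $\partial_1^{k-1}y$. By \eqref{hy}, \eqref{hq} and \eqref{sh2} we get $\gamma\|\partial_1^kz\|_{r_k}\le C\cR$.

Every term of $\|u\|_Y$ is now bounded by $C\gamma^{-1/4}\cR$. This proves Proposition \ref{Ploc}.\qed

\subsection{Proof of estimate \eqref{est}}
Let $f\in C_0^\infty(\R\times\overline\Omega)$. Subtracting $\hat H$ times the first equation of \eqref{LIN} from the third, we obtain
\[
L(\hat U)u+Bu=(f_1,f_2,-\hat Hf_1,f_3).
\]
The solution is smooth, and $e^{-\gamma t}u\in H^s$ for large $\gamma$. The third equation of \eqref{LIN} gives
\[
\partial_t\dv b+\dv(\hat v\dv b)=0\ \text{ in }\Omega,\qquad
\partial_t(b\cdot n)+\dv_\Gamma\big((b\cdot n)\hat v\big)=0\ \text{ on }\Gamma .
\]
So $\dv b=0$, and $b\cdot n=0$ on $\Gamma$.

Take a partition of unity $\chi_i$ in space-time that is invariant under integer time translations, and put $u_i=\chi_ie^{-\gamma t}u$. The corresponding $F$ and $d$ are smooth matrices applied to $e^{-\gamma t}f$ and $e^{-\gamma t}u$. We use Proposition \ref{Ploc} in the boundary patches and the usual $H^s_\gamma$ estimate in the others. Summing squares, and using \eqref{HY} for $f$,
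\[
\sum_i\|u_i\|_Y^2\le C\gamma^{-1/2}\Big(\sum_i\|u_i\|_Y^2+\|e^{-\gamma t}f\|^2_{H^s_\gamma}\Big).
\]
For fixed large $\gamma$ it follows that $\|e^{-\gamma t}u\|_{H^K}\le C\|e^{-\gamma t}f\|_{H^{3K/2-3/4}}$ on $\R\times\Omega$.

Interpolation between $K=2$ and a large even $K$ gives this bound for all $(s,\sigma)$ in statement 1. Since $u$ on $Q_T$ depends only on $f$ on $Q_T$, extension and density give \eqref{est}.\qed

\section{Proof of Theorem \ref{T2}}\label{p2}

\subsection{The weighted a priori estimate}
The weights $x_1^{\omega_k}$ with $a=1/3$ express the same balance as the layer above, $x_1\sim\Lambda^{-3/2}$. Unlike the norm $Y$, they involve only integer derivatives. We use the notation \eqref{MN}.

\begin{proposition}\label{Pap}
Let $U$ be a smooth solution of $L(\hat U)U+B(x,\hat U)U=0$, with $v\cdot n=H\cdot n=0$ on $\Gamma$ and $B$ smooth. If $a=1/3$, assume also $\dv H=0$. Then, for $m\ge m_0$,
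\begin{equation}\label{ap}
\tn{U(t)}_m^2\le C\big(N(0)+tM\big)\Big(1+C(M)\int_0^tN^2\,d\tau\Big).
\end{equation}
\end{proposition}

\begin{proof}
In interior patches this is the usual energy estimate, combined with Lemma \ref{Lprod}. In a boundary patch let $V=\chi U$. Then $LV=F$, with $\tn F_m\le C(M)N$. We write $\partial^\beta=\partial_1^k\bar\partial^\alpha$, where $\bar\partial=(\partial_t,\partial_2,\partial_3)$ and $k+|\alpha|\le m$. By Lemma \ref{Lprod},
\begin{equation}\label{LW}
\|x_1^{\omega_k}L\partial^\beta V\|\le C(M)N .
\end{equation}
By Lemma \ref{Lemb} the coefficients are Lipschitz, and $|A_1-E|\le C(M)x_1$. So for $\nu>0$ and smooth $W$,
\begin{equation}\label{en}
\begin{split}
\frac d{dt}\int x_1^{2\nu}A_0W\cdot W\le{}&C(M)\big(\|x_1^\nu W\|^2+\|x_1^\nu LW\|^2\big)\\
&+4\nu\int x_1^{2\nu-1}|W_q|\,|W_{v_1}| .
\end{split}
\end{equation}
For $\nu=0$ the last term is replaced by $2\int_{x_1=0}W_qW_{v_1}$.

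\smallskip
\emph{Step 1: the noncharacteristic components.} Let $k\ge2$ and $\mathcal D=\partial_1^{k-1}\bar\partial^\alpha$. Applying $\mathcal D$ to the equation gives
\begin{equation}\label{sub}
E\partial^\beta V=-\sum_{j\ne1}A_j\partial_j\mathcal DV+R,\qquad
R=\mathcal DF-[\mathcal D,L]V-(A_1-E)\partial^\beta V .
\end{equation}
The derivative $\partial_1[\mathcal D,L]V$ is a sum of the products in Lemma \ref{Lprod}(ii). Hence \eqref{hardy} gives $\|x_1^{(\omega_k-1)_+}R\|\le C(M)N$. Since $(\omega_k-1)_+\le\omega_{k-1}$, we deduce
\begin{equation}\label{g1}
\|x_1^{\omega_{k-1}}\partial^\beta(V_q,V_{v_1})\|\le C(M)N\qquad(k\ge2).
\end{equation}

Now let $a=1/3$. By \eqref{divb} and $\dv H=0$, the bound \eqref{g1} also holds for $V_{H_1}$. In the $v_1$-row of \eqref{sub}, the sum involves only $V_{v_1}$ and $V_{H_1}$. We apply \eqref{g1} to these components, with $k-1$ in place of $k$. Since $(\omega_k-1)_+\le\omega_{k-2}$, we obtain
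\begin{equation}\label{g2}
\|x_1^{\omega_{k-2}}\partial^\beta V_q\|\le C(M)N\qquad(k\ge3,\ a=1/3).
\end{equation}

\emph{Step 2: the energies.} We apply \eqref{en} with the following choices.
\begin{itemize}
\item If $k=0$, take $\nu=0$ and $W=\bar\partial^\alpha V$. Then $W_{v_1}=0$ on the wall.
\item If $k=1$, take $\nu=0$ and $W=\bar\partial^\alpha(\partial_1V-F_{v_1}e_q)$, where $e_q$ is the first basis vector. The $v_1$-row gives $W_q=0$ on the wall. The first derivatives of $\bar\partial^\alpha F$ are bounded in $L^2$ by $\tn F_m$. This controls $\|LW\|$, and also $\frac d{dt}\|\bar\partial^\alpha F\|^2$.
\item If $k=2$, take $\nu=1/2$ and $W=\partial^\beta V$. The last term of \eqref{en} is bounded by \eqref{g1}, as $\omega_1=0$.
\item If $k\ge3$, take $\nu=\omega_k$ and $W=\partial^\beta V$. For $a=1/2$ we have $2\nu-1=2\omega_{k-1}$, and we use \eqref{g1}. For $a=1/3$ we have $2\nu-1=\omega_{k-2}+\omega_{k-1}$, and we use \eqref{g1} and \eqref{g2}.
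\end{itemize}
Let $\mathcal E$ be $\tn V_m$ with the weight $x_1^{\omega_2}$ replaced by $x_1^{1/2}$. With \eqref{LW} we have proved
\begin{equation}\label{cE}
\mathcal E(t)^2\le C(N(0))+C(M)\int_0^tN^2\,d\tau .
\end{equation}
This finishes the case $a=1/2$.

\smallskip
\emph{Step 3: the terms with $k=2$ when $a=1/3$.} If $|\alpha|\le m-3$, then $\|x_1^{1/3}\partial^\beta V\|\le C\mathcal E$ by \eqref{hardy}.

Next let $\partial^\beta V=\partial_1\partial_jg$, with $j\in\{2,3\}$, $g=\partial_1\bar\partial^{\alpha'}V$ and $|\alpha'|=m-3$. Two integrations by parts and \eqref{hardy} give
\begin{equation}\label{interp}
\|x_1^{1/3}\partial_1\partial_jg\|^2=\int\big(x_1^{2/3}\partial_1^2g+\tfrac23x_1^{-1/3}\partial_1g\big)\cdot\partial_j^2g\le C\mathcal E^2 .
\end{equation}

There remains $W=\partial_1^2\partial_t^{m-2}V$. Let $\mathcal D_1=\partial_1\partial_t^{m-2}$, $\mathcal D_2=\partial_1^2\partial_t^{m-3}$ and $R_i=\mathcal D_iF-[\mathcal D_i,L]V$. The projector $\Pi=I-E^2$ annihilates $E$, so
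\begin{align*}
EW&=R_1-(A_1-E)W-\sum_{j\ne1}A_j\partial_j\mathcal D_1V,\\
\Pi A_0W&=\Pi\Big(R_2-(A_1-E)\partial_1\mathcal D_2V-\sum_{j=2,3}A_j\partial_j\mathcal D_2V\Big).
\end{align*}
Since $A_0>0$, we have $|W|\le C(|EW|+|\Pi A_0W|)$. Lemma \ref{Lemb}(i), applied to $(\hat v_1,\hat H_1)$ at $t=0$ and to their time derivatives, gives $|A_1-E|\le C(N(0)+tM)\,x_1^{1/3}$. Using \eqref{interp} for the last sum, we get
\[
\|x_1^{1/3}W\|\le C(N(0)+tM)\big(\mathcal E+\|x_1^{1/3}R_1\|+\|x_1^{1/3}R_2\|\big).
\]
Finally, $\|x_1^{1/3}\partial_tR_i\|\le C(M)N$ by Lemma \ref{Lprod}. So $\|x_1^{1/3}R_i\|^2$ obeys the bound \eqref{cE} as well, and \eqref{ap} follows.
\end{proof}

\subsection{Smooth solutions}
\begin{lemma}\label{Lsm}
If $U_0\in C^\infty(\overline\Omega)$ is admissible of every order, then \eqref{NL} has a $C^\infty$ solution on some time interval.
\end{lemma}

\begin{proof}
The iteration is of the type used in \cite{YM}. The bilinear form $\mathsf b(\xi,\eta)=\eta\cdot(\xi\cdot\nabla)n$ is symmetric. Put
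\[
B(x,\hat U)U=\big(0,\,0,\,n\{\mathsf b(\hat v,H)-\mathsf b(\hat H,v)\},\,0\big),
\]
so that $B(x,U)U=0$. If $L(\hat U)U+B(x,\hat U)U=0$ and $v\cdot n=0$ on $\Gamma$, the first and third rows give $\hat D_t(H\cdot n)=0$ on $\Gamma$.

The induction equation on $\Gamma$ shows recursively that $H_j\cdot n=0$ for all $j$. By Borel's construction there is a smooth $U^0$ with $\partial_t^jU^0(0)=U_j$ for all $j$, and with $v^0\cdot n=H^0\cdot n=0$ on $\Gamma$. Define $U^{i+1}$ by
\[
L(U^i)U^{i+1}+B(x,U^i)U^{i+1}=0,\qquad v^{i+1}\cdot n=0\ \text{ on }\Gamma,\qquad U^{i+1}(0)=U_0 .
\]
By induction each iterate is smooth, has the time derivatives $U_j$ at $t=0$, and satisfies $H^i\cdot n=0$ on $\Gamma$.

We apply \eqref{ap} with $a=1/2$. For $m=11$, a continuity argument bounds the iterates on a common interval and keeps their values in a compact subset of $\mathcal U$. For $m>11$, suppose that level $m-1$ is bounded on this interval. Then $Y_i=\tn{U^i}_m^2$ satisfies $Y_{i+1}\le C+C\int_0^t(Y_{i+1}+Y_i)$, so level $m$ is bounded there too.

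The $L^2$ energy estimate for $U^{i+1}-U^i$ gives convergence in $L^2$. By \eqref{emb} and interpolation the convergence holds in $C^\infty$. The limit satisfies $\partial_t\dv H+\dv(v\dv H)=0$, hence $\dv H=0$.
\end{proof}

The next lemma follows the approximation argument of Rauch and Massey \cite{RM}.

\begin{lemma}\label{Ldata}
Let $m\ge3$. Every $U_0\in H^m$ admissible of order $m$ is the limit in $H^m$ of smooth data admissible of every order.
\end{lemma}

\subsection{End of the proof}
From now on $a=1/3$. First let $U_0$ be smooth and admissible of every order. Let $U$ be the maximal smooth solution, defined on $[0,T^*)$. We apply \eqref{ap} with $\hat U=U$.

For $m=3$, $N(0)$ is bounded in terms of $\|U_0\|_{H^3}$, since $U_j\in H^{3-j}$. A continuity argument gives $T>0$, with the dependence stated in the theorem, such that $\tn U_3$ is bounded for $t<\min(T,T^*)$. The values of $U$ stay in a compact subset of $\mathcal U$, because $|\partial_tU|\le C\tn U_3$.

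For $m\ge4$, $M$ involves only level $m-1$. Induction and Gronwall's lemma bound $\tn U_m$ on the same interval, in terms of $\|U_0\|_{H^m}$. If $T^*\le T$, then by \eqref{emb} the solution extends smoothly to $t=T^*$, and Lemma \ref{Lsm} continues it. Hence $T^*>T$.

Let $U,\tilde U$ be two $C^1$ solutions. Their difference satisfies
\[
L(U)(U-\tilde U)=\big(L(\tilde U)-L(U)\big)\tilde U ,
\]
and its boundary term vanishes by \eqref{A1}. Therefore
\begin{equation}\label{diff}
\|U(t)-\tilde U(t)\|_{L^2}\le C\|U(0)-\tilde U(0)\|_{L^2},
\end{equation}
with $C$ depending on the $C^1$ norms. This proves uniqueness.

For general $U_0$, take the approximations of Lemma \ref{Ldata}. The corresponding solutions exist on a common interval and are bounded in $\tn\cdot_m$, hence in $C^{1,1/12}(\overline\Omega)$. By \eqref{diff} and interpolation they converge in $C([0,T];C^1(\overline\Omega))$. By the equation, their time derivatives converge uniformly too.

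The limit solves \eqref{NL} and inherits the bound on $\tn\cdot_m$. Since $m-\omega_m=(2m+1)/3$, \eqref{emb} gives the stated Sobolev regularity. The same use of \eqref{diff} gives the continuous dependence.\qed

\appendix
\section{Proof of some technical lemmata}\label{A}

\subsection{Proof of Lemma \ref{Lemb}}
In this subsection $H^\vartheta$ denotes the Sobolev space in $(x_2,x_3)$. Mixed norms are taken with $x_1$ outside.

(i) For a function of $x_1$ and any $l>0$, the Cauchy--Schwarz inequality gives
\[
|g(x_1)|\le l^{-1/2}\|g\|_{L^2}+\sqrt3\,l^{1/6}\|x_1^{1/3}\partial_1g\|_{L^2}.
\]
We apply this to the tangential Fourier transform, with $l=\langle\xi\rangle^{-3/2}$, and obtain
\[
\|g\|_{L^\infty H^{1/4}}\le C\big(\|g\|_{L^2H^1}+\|x_1^{1/3}\partial_1g\|\big)\le C\tn u_{j+1}.
\]
In the last step, the term where $\partial_1$ falls on the weight occurs only for $\beta_1\ge2$, and it is bounded by \eqref{hardy}.

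By interpolation $g\in L^pH^{1/4+3/(2p)}$, which embeds in $L^p(\R^3_+)$ for $2\le p\le14/3$. With one more tangential derivative, $g\in L^\infty H^{5/4}\subset L^\infty$. For $j\le1$ we also have $\|g(x_1)-g(\tilde x_1)\|_{H^1}\le C|x_1-\tilde x_1|^{1/6}\tn u_3$. Interpolation in $H^{9/8}$ gives the H\"older bound.

Now let $\beta_1=0$ and $u_{|x_1=0}=0$. The derivative $\partial_1g$ carries no weight, so $g\in H^1_0(\R^3_+)$. By the inequalities of H\"older, Hardy and Sobolev,
\[
\|x_1^{-1/3}g\|_{L^{18/5}}\le\|g/x_1\|^{1/3}\|g\|_{L^6}^{2/3}\le C\tn u_{j+1}.
\]
Moreover $\|g(x_1)\|_{H^1}\le x_1^{1/2}C\tn u_{j+2}$ and $\|g(x_1)\|_{H^{3/2}}\le C\tn u_{j+2}$. Hence $\|g(x_1)\|_{H^{7/6}}\le Cx_1^{1/3}\tn u_{j+2}$, which gives the last bound.

(ii) Let $k=\beta_1$. Since the weight is nondecreasing,
\[
\|g\|^2_{L^\infty H^2}\le2\|g\|_{L^2H^2}\|x_1^{\omega_k}\partial_1\partial^\beta u\|_{L^2H^2}.
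\]
The last factor is at most $C\tn u_{j+4}$, by \eqref{hardy} and $\omega_{k+2}\le\omega_k+1$. The other two bounds follow from $\|g/x_1\|\le2\|\partial_1g\|$ and $\|g(x_1)\|_{H^2}\le x_1^{1/2}\|\partial_1g\|_{L^2H^2}$.\qed

\subsection{Proof of Lemma \ref{Llayer}}
Let $\lambda=(\gamma^2+|\xi'|^2)^{1/2}$. By scaling,
\[
\big\|\partial_{\xi'}^\alpha\big(\phi(x_1\lambda^{3/2})\lambda^j\big)\big\|_{L^2(dx_1)}\le C_\alpha\lambda^{j-3/4-|\alpha|}.
\]
So this is a tangential symbol of order $j-3/4$ with values in $L^2(\R_+)$. The operations $\partial_1$, $x_1$ and $x_1\partial_1$ preserve its form, and change $j$ by $3/2$, $-3/2$ and $0$. The symbol is scalar, and $\cM_0$ does not depend on $x_1$. Thus the commutator with $\cM_0$ has the same order as the symbol. Sobolev continuity of pseudo-differential operators with a parameter gives \eqref{order} for integer $r$, and interpolation gives it for real $r$.\qed

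\subsection{Proof of Lemma \ref{Lprod}}
Note that $\omega_k+\omega_l\le\omega_{k+l}$, and that $\omega_k+\omega_l=\omega_{k+l-1}$ when $k,l\ge1$.

(i) A derivative of order at most $m$ of $G(x,\hat U,U)$ is a sum of bounded functions times products of derivatives of $(\hat U,U)$. Distribute the weight among the factors. Put a factor of highest order in $L^2$, and the others, which have order at most $m/2$, in $L^\infty$. By Lemma \ref{Lemb} the latter are bounded by $CM$, with one exception. This is the product of two second derivatives when $a=1/3$ and $m=4$; there the $L^2$ factor is at most $CM$ and the other is at most $CN$.

(ii) By (i), the localized coefficients are bounded by $C(M)N$ at level $m$ and by $C(M)$ at level $m'$. Both factors have order between $1$ and $m$, and the orders add up to at most $m+1$.

Their natural weights add up to at most $\omega_{\beta_1}$, unless $j=1$, $\beta_1'=0$ and $\beta_1\ge1$. In that case there is an excess $x_1^a$. But then $|\beta'|\le m-1$, the second factor has order at least $2$, and $\partial^{\beta'}A_1=\partial^{\beta'}(A_1-E)$ vanishes on the wall. So we can use the bounds of Lemma \ref{Lemb} with the factor $x_1^{-a}$.

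Let $a=1/3$. If one factor has order $1$, we put it in $L^\infty$ and the other in $L^2$. Otherwise both orders lie in $[2,m-1]$. We then use $L^4\times L^4$, or $L^{18/5}\times L^{9/2}$ in the exceptional case. The two levels required are at most $m$ and add up to at most $m+3$. So at most one of them exceeds $m'$.

Let $a=1/2$. We put the factor of lower order in $L^\infty$, which requires level at most $[(m+1)/2]+4\le m'$. The other factor is put in $L^2$.\qed

\subsection{Proof of Lemma \ref{Ldata}}
Approximate $U_0$ in $H^m$ by smooth functions, and apply the Leray projector to the magnetic field. This secures the conditions on $H_0$. We then modify only $q$ and $v_1$.

For $j<m$, the map $U_0\mapsto\beta_j:=v_j\cdot e_1{}_{|\Gamma}$ is continuous from $H^m$ to $H^{m-j-1/2}(\Gamma)$. Once $\beta_0=0$, we have $A_1=E$ on $\Gamma$. The only term of $U_j$ with $j$ normal derivatives is then $(-A_0^{-1}E)^j\partial_1^jU_0$. The vector $A_0^{-1}e_q$ has $q$-component $\mu^{-1}+|H|^2$ and no $v_1$-component, while $A_0^{-1}e_{v_1}=\rho^{-1}e_{v_1}$. Hence
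\[
\beta_j=c_j\,\partial_1^j\varpi_j+(\text{terms with fewer than $j$ normal derivatives}).
\]
Here $\varpi_j=q$ for odd $j$, $\varpi_j=v_1$ for even $j$, and $c_j$ is a nonvanishing function of $U_0{}_{|\Gamma}$.

For $j=0,1,\dots$ in turn, add to $\varpi_j$ a smooth function whose normal derivatives on $\Gamma$ vanish up to order $j-1$, and whose $j$-th normal derivative is $-\beta_j/c_j$. This makes $\beta_j=0$ and does not affect the earlier conditions.

For $j<m$, $\beta_j$ tends to zero in $H^{m-j-1/2}(\Gamma)$ along the approximating sequence. So the correction can be chosen to tend to zero in $H^m$. For $j\ge m$, take a correction of the form $x_1^j\chi(x_1/\varepsilon_j)g_j(x_2,x_3)$. Its $H^j$ norm is $O(\varepsilon_j^{1/2})$. If the $\varepsilon_j$ are small enough, the sum of these corrections is smooth and as small as we wish in $H^m$.\qed

\section{An example: optimality of the exponent}\label{B}

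We prove statement 2 of Theorem \ref{T1}. Write $\rho,\mu$ for the constants $\hat\rho,\hat\mu$, and let $c=|h|\,\big(\rho(1+\mu h^2)\big)^{-1/2}$. For a large integer $\lambda$ take $f_1=f_3=0$ and $f_2=\varphi e_2$, where
\[
\varphi=x_1\chi(\lambda x_1)\,\theta(t)\,e^{i\lambda(x_2-ct)} .
\]
Here $\chi$ is a cutoff equal to $1$ near $0$, and $0\not\equiv\theta\in C_0^\infty(0,T)$. Complex sources are allowed, by linearity. For every $s\ge0$,
\begin{equation}\label{fs2}
\|f\|_{H^s}\le C\lambda^{s-3/2}.
\end{equation}

The solution is smooth, independent of $x_3$, and proportional to $e^{i\lambda x_2}$. It satisfies $\partial_tb_2=-h\partial_1v_1$ and $\partial_1b_1=-\partial_2b_2$. Eliminating $v$ and $b_1$ from \eqref{LIN}, we find
\[
P_0b_2=hP_1q+h\partial_2\varphi,\qquad h\partial_1^2q=P_2b_2,\qquad\partial_1q_{|x_1=0}=0,
\]
where
\[
P_0=\rho(1+\mu h^2)(\partial_t^2-c^2\partial_2^2),\qquad P_1=\rho\mu\partial_t^2-\partial_2^2,\qquad P_2=\rho\partial_t^2-h^2\partial_2^2 .
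\]
Since $\varphi$ is linear in $x_1$ near the wall, the traces $\kappa_j=\partial_1^{2j+1}b_2{}_{|x_1=0}$ solve the closed system
\[
P_0\kappa_0=ih\lambda\,\theta\,e^{i\lambda(x_2-ct)},\qquad P_0\kappa_j=P_1P_2\kappa_{j-1}\quad(j\ge1).
\]

Write $\kappa_j=k_j(t)e^{i\lambda(x_2-ct)}$. On such functions $P_0$ acts as $\rho(1+\mu h^2)(\partial_t^2-2ic\lambda\partial_t)$. The product $P_1P_2$ acts as $c'\lambda^4$ plus lower powers of $\lambda$, with
\[
c'=(1-\rho\mu c^2)(h^2-\rho c^2)>0 .
\]
If $k''-2ic\lambda k'=g$, with $k$ and $g$ smooth and zero for $t\le0$, integration by parts gives $k=-(2ic\lambda)^{-1}\int_0^tg+O(\lambda^{-2})$. This holds in each $C^r([0,T])$, with an error controlled by finitely many derivatives of $g$. By induction,
\[
k_j=c_j\lambda^{3j}\big(\partial_t^{-j-1}\theta+O(\lambda^{-1})\big),\qquad c_j\ne0 .
\]
The trace theorem now gives, for large $\lambda$,
\begin{equation}\label{low}
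\|u\|_{H^{\sigma'}(Q_T)}\ge C^{-1}\lambda^{3j}\qquad\text{whenever }\sigma'>2j+\tfrac32 .
\end{equation}

Suppose that \eqref{est} holds with $s=\frac32\sigma-\frac34-\varepsilon$ for some $\varepsilon>0$. Choose $j$ with $2j+\frac32>\sigma$, and let $\sigma_1=2j+3$. By \eqref{fs2}, this assumption and statement 1,
\[
\|u\|_{H^\sigma}\le C\lambda^{\frac32\sigma-\frac94-\varepsilon},\qquad
\|u\|_{H^{\sigma_1}}\le C\lambda^{\frac32\sigma_1-\frac94}.
\]
Interpolation gives $\|u\|_{H^{\sigma'}}\le C\lambda^{\frac32\sigma'-\frac94-\vartheta\varepsilon}$, with $\vartheta=(\sigma_1-\sigma')/(\sigma_1-\sigma)$. For $\sigma'$ slightly above $2j+\frac32$ the exponent is smaller than $3j$. This contradicts \eqref{low}.\qed

\end{document}
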